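\documentclass[10pt]{article}
\usepackage{palatino}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\mB}{\boldsymbol{B}}
\newcommand{\mJ}{\boldsymbol{J}}
\newcommand{\mL}{\boldsymbol{L}}
\newcommand{\mT}{\boldsymbol{T}}
\newcommand{\ve}{\boldsymbol{e}}
\newcommand{\vs}{\boldsymbol{s}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\tl}{\widetilde{\lambda}}
\newcommand{\trace}{\operatorname{trace}}
\renewcommand{\Re}{\operatorname{Re}}
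\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Sharp bounds for eigenvalue sums of time-frequency limiting operators: the prolate spheroidal eigenvalues are extremal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How much energy can $K$ orthonormal signals with a common frequency band place in a set of times of given measure? Donoho and Stark conjectured in 1989 that for $K=1$ the best set is an interval, and Abreu and Speckbacher recently proved this. We solve the problem for every $K$ and every time-bandwidth product. The optimal sets are exactly the intervals, and the optimal value is the sum of the first $K$ eigenvalues of the prolate spheroidal wave functions (PSWFs). Thus the PSWF eigenvalues majorize the concentration eigenvalues of every set of the same measure. We prove the corresponding theorem for the discrete prolate spheroidal sequences (DPSSs): the eigenvalues of the prolate matrix majorize those of every Toeplitz matrix of the same size and trace whose symbol lies between $0$ and $1$. It follows that intervals minimize every concave trace, including the free-fermion entanglement entropy, and that they minimize the gap probability and the number variance of the sine process. Both theorems come from a new subordination principle for truncated Toeplitz operators, which also yields a version of Littlewood's subordination theorem for finite Toeplitz matrices in every unitarily invariant norm.
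\end{abstract}

\section{Introduction}
\label{sec:Intro}
The theory of time-frequency concentration developed by Slepian, Landau, and Pollak starts from an interval of times and an interval of frequencies \cite{SlepianPollak,Slepian78}. The best concentrated signals are then the prolate spheroidal wave functions (PSWFs) in continuous time and the discrete prolate spheroidal sequences (DPSSs) in discrete time. Applications usually involve many of these signals at once, and so their performance is governed by sums of eigenvalues. The leading sums measure the leakage of Thomson's multitaper estimator \cite{Thomson}, and the trailing sums measure how well sampled bandlimited signals fit in a subspace of given dimension \cite{DavenportWakin}. Karnik, Romberg, and Davenport \cite{KRD} obtained explicit non-asymptotic estimates for both kinds of sums.

The same eigenproblem makes sense when one of the two intervals is replaced by an arbitrary set, as happens for multiband signals or for observations with gaps. One then wants to know whether the prolate eigenvalues are a fundamental limit, or whether a better chosen set of the same measure could outperform them. For the largest eigenvalue this is the conjecture of Donoho and Stark \cite{DS89}, which was proved in 2026 by Abreu and Speckbacher \cite{AS}. The largest eigenvalue, however, concerns a single signal. It gives very little information about the transition of the spectrum from $1$ to $0$, which is what determines the quantities above.

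In this paper we show that the prolate spectrum is extremal as a whole. For every $K$, the sum of the $K$ largest eigenvalues is maximized by intervals and by no other set. This holds in discrete and in continuous time, with no error term and no regularity assumption on the set. The proof does not deform the set or estimate any eigenfunction. We show instead that a direct sum of copies of the prolate operator, written in a suitable orthonormal basis, has the operator of the given set in every diagonal block.

Section~\ref{sec:Prelim} fixes notation. Section~\ref{sec:Results} reviews earlier work and states the new results. The block decomposition is constructed in Section~\ref{sec:Main}, and it is applied to the DPSS and PSWF eigenvalues in Sections~\ref{sec:DPSS} and \ref{sec:PSWF}. Section~\ref{sec:Example} gives a small numerical example. Two appendices contain a standard lemma on invariant subspaces and the proofs of the corollaries.

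\section{Mathematical Preliminaries}
\label{sec:Prelim}
If $A$ is a Hermitian matrix or a positive compact operator, we list its eigenvalues in decreasing order starting from index $0$, and we write $\Lambda_K(A)$ for the sum of the first $K$. Ky Fan's maximum principle \cite{Fan} states that
\begin{equation}
\label{eq:KyFan}
\Lambda_K(A)=\max\{\trace(A\Pi):\ \Pi \text{ is an orthogonal projection of rank } K\}.
\end{equation}
The maximum is attained by the projection onto the first $K$ eigenvectors. If the eigenvalues with indices $K-1$ and $K$ are different, there is no other maximizer. The eigenvalues of $A$ \emph{majorize} those of $A'$ if $\trace A'=\trace A$ and $\Lambda_K(A')\le\Lambda_K(A)$ for all $K$. We write $\ii=\sqrt{-1}$ and $\Re A=\frac12(A+A^*)$.

\subsection{Toeplitz matrices and discrete prolate spheroidal sequences}
\label{sec:PrelimDPSS}
We identify a frequency $f$ with the point $z=e^{2\pi\ii f}$ of the unit circle $\T$, which carries the normalized Lebesgue measure $m$. Let $\cP_N$ be the space of polynomials in $z$ of degree less than $N$. For $\varphi\in L^\infty(\T)$, the compression to $\cP_N$ of multiplication by $\varphi$ is the Toeplitz matrix
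$$\mT_N(\varphi)[j,k]=\int_\T\varphi(z)z^{k-j}\,dm(z)\quad\text{for}\quad j,k=0,\ldots,N-1.$$
For real $\varphi$ we denote its eigenvalues by $\lambda_k(\varphi)$. When $\varphi=1_E$, they measure how well signals of length $N$ can be concentrated in the frequency set $E$.

For the arc $E=\{|f|\le W\}$, where $0<W<\frac12$, we obtain the prolate matrix
$$\mB[j,k]=\frac{\sin[2\pi W(j-k)]}{\pi(j-k)}.$$
Its eigenvectors $\vs_0,\ldots,\vs_{N-1}$ are the timelimited DPSSs, and we denote its eigenvalues by $\lambda_k(N,W)$. We use two facts from \cite{Slepian78}. The eigenvalues of $\mB$ are distinct, and $\mB$ commutes with a real symmetric tridiagonal matrix $\mJ$ whose off-diagonal entries $\mJ[n-1,n]=n(N-n)/2$ are non-zero. In particular, each $\vs_k$ is an eigenvector of $\mJ$.

\subsection{Concentration operators and prolate spheroidal wave functions}
Let $PW_\Omega$ be the space of signals in $L^2(\R)$ bandlimited to the angular frequencies $[-\Omega,\Omega]$. Its elements extend to entire functions and tend to $0$ along the real axis. For a weight $\varphi:\R\to[0,1]$ with $\int\varphi=T\in(0,\infty)$, let $\cA(\varphi)$ be the compression to $PW_\Omega$ of multiplication by $\varphi$. This operator is positive and injective, and its trace is $2c/\pi$, where $c=\Omega T/2$. We denote its eigenvalues by $\tl_k(\varphi)$.

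When $\varphi$ is the indicator of $[-\frac T2,\frac T2]$, the eigenfunctions are the PSWFs. The eigenvalues then depend only on $c$, and we denote them by $\tl_k(c)$. They are distinct \cite{SlepianPollak}.

\subsection{Model spaces}
\label{sec:Model}
One formalism covers both settings. Let $H^2\subset L^2(\T)$ be the Hardy space of the unit disk $\D$. An \emph{inner function} is a bounded analytic function $u$ on $\D$ with $|u|=1$ almost everywhere on $\T$. The rational inner functions are the finite Blaschke products. The \emph{model space} of $u$ is $\cK_u=H^2\ominus uH^2$, and the compression $A_u(\varphi)$ of multiplication by $\varphi$ to $\cK_u$ is called a truncated Toeplitz operator \cite{Sarason}. If $u$ is a finite Blaschke product, then $\cK_u$ consists of rational functions that are bounded on $\T$.

For $u(z)=z^N$ we have $\cK_u=\cP_N$ and $A_u(\varphi)=\mT_N(\varphi)$. For the continuous setting, take $\tau$ in the upper half-plane $\C_+$ and put
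$$C_\tau(x)=\frac{x-\tau}{x-\overline\tau},\qquad (U_\tau F)(x)=\sqrt{\frac{\Im\tau}{\pi}}\,\frac{F(C_\tau(x))}{x-\overline\tau},\qquad u_\tau=\exp(2\ii\Omega\,C_\tau^{-1}).$$
The map $U_\tau:L^2(\T)\to L^2(\R)$ is unitary and takes $H^2$ onto the Hardy space of $\C_+$. By the Paley--Wiener theorem, it takes $\cK_{u_\tau}$ onto the space $e^{\ii\Omega x}PW_\Omega$ of signals with frequencies in $[0,2\Omega]$. Hence
\begin{equation}
\label{eq:Transfer}
\cA(\varphi)\ \text{ is unitarily equivalent to }\ A_{u_\tau}(\varphi\circ C_\tau^{-1}).
\end{equation}

\section{Eigenvalue Sums}
\label{sec:Results}

\subsection{Prior results on prolate eigenvalues}
Landau and Widom \cite{LandauWidom} determined the asymptotic number of eigenvalues in $(\epsilon,1-\epsilon)$ for dilates of a fixed finite union of intervals. That number is proportional to the number of intervals, which suggests that a single interval gives the sharpest transition. For a single interval, Karnik, Romberg, and Davenport \cite{KRD} proved non-asymptotic upper bounds with the asymptotically correct leading constant, and they deduced bounds on the leading and trailing eigenvalue sums. More recent estimates treat very small thresholds \cite{Kulikov}, higher dimensions \cite{KulikovLarsen}, and multiband prolate matrices \cite{GHM}. These works estimate the spectrum of a given set. They do not compare different sets exactly at a finite time-bandwidth product.

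\subsection{Prior results on extremal sets}
Donoho and Stark \cite{DS89} conjectured that $\tl_0(1_E)\le\tl_0(c)$ whenever $|E|=T$, and they proved this for small time-bandwidth products by a rearrangement argument \cite{DS93}. Abreu and Speckbacher \cite{AS} proved the full conjecture, and Zelent \cite{Zelent} has studied its stability. Nicola and Tilli \cite{NicolaTilli} had earlier solved the analogous problem for the short-time Fourier transform with a Gaussian window. All of these results concern the largest eigenvalue.

Nicola, Riccardi, and Tilli \cite{NRT} study the existence of sets that maximize sums of eigenvalues of localization operators. In the bandlimited setting they also show that a maximizer of the largest eigenvalue is a finite union of intervals. To our knowledge, the maximizers of the sums with $K\ge2$ have not been identified in this setting.

\subsection{New results}
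\label{sec:New}
Our two main theorems identify the maximizers for every $K$.

\begin{theorem}
\label{thm:DPSS}
Let $N\ge2$ and $W\in(0,\frac12)$, and let $\varphi:\T\to[0,1]$ be measurable with $\int\varphi\,dm=2W$. Then
$$\sum_{k=0}^{K-1}\lambda_k(\varphi)\le\sum_{k=0}^{K-1}\lambda_k(N,W)\quad\text{for}\quad 1\le K\le N-1.$$
For each such $K$, equality holds if and only if $\varphi$ is almost everywhere the indicator of an arc.
\end{theorem}

\begin{theorem}
\label{thm:PSWF}
Let $\Omega,T>0$ and $c=\Omega T/2$, and let $\varphi:\R\to[0,1]$ be measurable with $\int\varphi=T$. Then
$$\sum_{k=0}^{K-1}\tl_k(\varphi)\le\sum_{k=0}^{K-1}\tl_k(c)\quad\text{for}\quad K\ge1.$$
For each $K$, equality holds if and only if $\varphi$ is almost everywhere the indicator of an interval.
\end{theorem}

The traces agree, so both theorems are majorization statements. By \eqref{eq:KyFan}, Theorem~\ref{thm:PSWF} says that any orthonormal $y_0,\ldots,y_{K-1}\in PW_\Omega$ and any set $E$ of measure $T$ satisfy
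$$\sum_{k=0}^{K-1}\int_E|y_k(t)|^2\,dt\le\sum_{k=0}^{K-1}\tl_k(c).$$
For $K=1$ this is the theorem of \cite{AS}, and we claim no novelty for $K=1$ in either setting. Our proof does not use that theorem. The eigenvalues cannot be compared one at a time, as Section~\ref{sec:Example} shows.

Theorem~\ref{thm:DPSS} turns the two sums estimated in \cite{KRD} into universal lower bounds. First, $K$ orthonormal tapers of length $N$ leak a total energy of at least $\sum_{k<K}(1-\lambda_k(N,W))$ outside any frequency set of measure $2W$. Second, consider sampled sinusoids whose frequency is uniformly distributed in such a set $E$. The least mean squared error with which a $K$-dimensional subspace can represent them is $\frac1{2W}\sum_{k\ge K}\lambda_k(1_E)$ \cite{DavenportWakin,ZhuWakin}. This is at least $\frac1{2W}\sum_{k\ge K}\lambda_k(N,W)$, so a contiguous band is the most compressible spectrum for every $K$.

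Majorization also compares all concave functions of the eigenvalues.

\begin{cor}
\label{cor:Traces}
Let $\Phi:[0,1]\to\R$ be continuous and concave with $\Phi(0)=0$. Under the hypotheses of Theorems~\ref{thm:DPSS} and \ref{thm:PSWF} respectively,
$$\sum_{k=0}^{N-1}\Phi(\lambda_k(\varphi))\ge\sum_{k=0}^{N-1}\Phi(\lambda_k(N,W))\qquad\text{and}\qquad\sum_{k=0}^\infty\Phi(\tl_k(\varphi))\ge\sum_{k=0}^\infty\Phi(\tl_k(c)),$$
where the series may equal $+\infty$. In particular,
\begin{equation}
\label{eq:LogBound}
\sum_{k=0}^\infty\tl_k(\varphi)\bigl(1-\tl_k(\varphi)\bigr)\ge\frac{1}{\pi^2}\log(4c).
\end{equation}
\end{cor}

Thus no set avoids the logarithmic transition found for intervals. The constant $1/\pi^2$ in \eqref{eq:LogBound} is optimal by \cite{LandauWidom}. For $\Phi(\lambda)=-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)$, the sum $\sum_k\Phi(\tl_k(1_E))$ is the entanglement entropy of the region $E$ in the ground state of the one-dimensional free Fermi gas \cite{GioevKlich}. Intervals therefore have the least entropy among all regions of a given length.

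\begin{cor}
\label{cor:Counts}
Let $X(E)$ be the number of eigenvalues of a Haar distributed $N\times N$ unitary matrix in a measurable set $E\subset\T$, or the number of points of the sine process in a set $E\subset\R$ of finite measure. Let $I$ be an arc or an interval of the same measure as $E$. Then
$$\mathbb{E}\,\Psi(X(E))\ge\mathbb{E}\,\Psi(X(I))$$
for every convex function $\Psi:\R\to\R$. In particular, $I$ minimizes the variance of $X(E)$ and the probability that $X(E)=0$.
\end{cor}

Theorem~\ref{thm:DPSS} is related to a general fact about composition of analytic functions. For $g$ analytic in $\D$, let $\mL_N(g)$ be the lower triangular $N\times N$ Toeplitz matrix whose first column contains the first $N$ Taylor coefficients of $g$.

\begin{theorem}
\label{thm:Subord}
Let $g$ be analytic in $\D$, and let $\vartheta:\D\to\D$ be analytic with $\vartheta(0)=0$. For every $N$, the eigenvalues of $\Re\mL_N(g)$ majorize those of $\Re\mL_N(g\circ\vartheta)$. Moreover, $\|\mL_N(g\circ\vartheta)\|\le\|\mL_N(g)\|$ in every unitarily invariant norm.
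\end{theorem}

This is a finite-dimensional form of Littlewood's subordination theorem \cite{Littlewood}. Some cases are classical. For the Frobenius norm it follows from Rogosinski's coefficient inequalities \cite{Rogosinski}. For the operator norm and the extreme eigenvalues it follows from the dilation of a nilpotent contraction to a multiple of the truncated shift, as used by Haagerup and de la Harpe \cite{HH}.

All three theorems rest on the following decomposition.

\begin{theorem}
\label{thm:Block}
Let $\theta$ be a finite Blaschke product with $\theta(0)=0$. Let $u$ and $v$ be inner functions such that, for some unimodular constant $\gamma$,
\begin{equation}
\label{eq:Norm}
v(w)=\gamma\prod_{z:\ \theta(z)=w}u(z)\quad\text{for almost every}\quad w\in\T.
\end{equation}
Then there are an integer $q\ge1$ and a unitary map $U:\cK_u\otimes\C^q\to\cK_v\otimes\C^q$ with the following property. For every $\varphi\in L^\infty(\T)$, each of the $q$ diagonal blocks of $U^*(A_v(\varphi)\otimes I_q)U$ equals $A_u(\varphi\circ\theta)$.
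\end{theorem}

Our method needs one of the two sets to be an interval, because this is what makes the signal space a model space. We do not treat the problem in which both sets are arbitrary, or the discrete problem with non-consecutive time indices.

\section{Proof of the Subordination Principle (Theorems~\ref{thm:Subord} and \ref{thm:Block})}
\label{sec:Main}

\subsection{Proof overview}
We first describe the idea for $u=v=z^N$. A union $E$ of $r$ arcs is the preimage of a single arc under a Blaschke product $\theta$ of degree $r$ with $\theta(0)=0$. Every $F\in\cP_N$ can be written as a polynomial in $\theta$ of degree less than $N$ with coefficients in $\cK_\theta$. This exhibits $\mT_N(1_E)$ as a compression of a direct sum of copies of $\mB$, which bounds the largest eigenvalue. It does not give the bound for sums, since the compression could use the top eigenvalue of several copies.

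To rule this out, we fill the whole direct sum with mutually orthogonal copies of $\cP_N$. The equation $\theta(z)=w$ has $r$ roots $z_1,\ldots,z_r$, and their product is a constant multiple of $w$. On a Hardy space $\cH$ of functions of all the roots, the chain
$$\cH\supset z_1^N\cH\supset z_1^Nz_2^N\cH\supset\cdots\supset z_1^N\cdots z_r^N\cH=w^N\cH$$
splits $\cH\ominus w^N\cH$ into $r$ orthogonal pieces. The whole space carries copies of $\mB$ in the variable $w$, while the $i$th piece carries copies of $\mT_N(1_E)$ in the variable $z_i$. Splitting along such a chain is a standard device for commuting isometries \cite{BCL}. The new step is to apply it to the roots of $\theta$.

We need the following form of the Wold decomposition, which is proved in Appendix~\ref{sec:Wold}.

\begin{lemma}
\label{lem:Wold}
Let $(\cX,\nu)$ be a probability space, and let $\zeta:\cX\to\T$ be measurable with absolutely continuous distribution. Let $\cH\subset L^2(\nu)$ be a closed subspace such that $\zeta\cH\subset\cH$ and $\cD=\cH\ominus\zeta\cH$ is finite-dimensional. Then $V(F\otimes h)=F(\zeta)h$ defines an isometry $V:L^2(\T)\otimes\cD\to L^2(\nu)$. For every inner function $u$,
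$$u(\zeta)\cH\subset\cH\qquad\text{and}\qquad\cH\ominus u(\zeta)\cH=V(\cK_u\otimes\cD).$$
\end{lemma}

\subsection{Constructing the space $\cH$}
\label{sec:Construct}
Write
$$\theta(z)=\kappa z\prod_{j=1}^{r-1}\frac{z-a_j}{1-\overline{a_j}z},\qquad|\kappa|=1,\quad|a_j|<1.$$
On $\T$, the map $\theta$ is a smooth $r$-sheeted covering. For $w\in\T$, the $r$ solutions of $\theta(z)=w$ are the roots of the monic polynomial
$$Q_w(z)=z\prod_{j=1}^{r-1}(z-a_j)-\overline\kappa\,w\prod_{j=1}^{r-1}(1-\overline{a_j}z),$$
whose coefficients are affine functions of $w$.

Let $\cX\subset\T^r$ be the set of lists $(z_1,\ldots,z_r)$ of distinct points with $\theta(z_1)=\cdots=\theta(z_r)$. We regard the coordinates $z_i$ and the common value $w=\theta(z_i)$ as functions on $\cX$. The constant term of $Q_w$ shows that
\begin{equation}
\label{eq:Product}
z_1z_2\cdots z_r=(-1)^{r+1}\overline\kappa\,w.
\end{equation}
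Let $\nu$ be the probability measure on $\cX$ obtained by choosing $w$ according to $m$ and then ordering the roots uniformly at random. Each $z_i$ has the absolutely continuous distribution $\frac1r|\theta'|\,dm$.

Define $\cH$ to be the closure in $L^2(\nu)$ of the polynomials in $z_1,\ldots,z_r$. It is invariant under multiplication by each $z_i$, and hence by $w$. Put
$$\cD=\cH\ominus w\cH,\qquad\cD_i=\cH\ominus z_i\cH,\qquad q=\dim\cD.$$
By \eqref{eq:Product} we have $w\cH\subset z_i\cH$, so $\cD_i\subset\cD$.

If $\eta_1,\ldots,\eta_r$ are unimodular functions on $\cX$ with $\eta_i\cH\subset\cH$, then the spaces $\eta_1\cdots\eta_i\cH$ decrease with $i$. Multiplication by a unimodular function is unitary on $L^2(\nu)$, and therefore
\begin{equation}
\label{eq:Telescope}
\cH\ominus\eta_1\cdots\eta_r\cH=\bigoplus_{i=1}^r\eta_1\cdots\eta_{i-1}\,(\cH\ominus\eta_i\cH).
\end{equation}

\begin{lemma}
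\label{lem:Dim}
We have $1\le q<\infty$, and $\dim\cD_i=q/r$ for each $i$.
\end{lemma}

\begin{proof}
The relation $Q_w(z_i)=0$ expresses $z_i^r$ through lower powers of $z_i$, with coefficients affine in $w$. So every polynomial in $z_1,\ldots,z_r$ is a linear combination of functions $w^nz_1^{n_1}\cdots z_r^{n_r}$ with $n\ge0$ and $0\le n_i<r$. Those with $n\ge1$ lie in $w\cH$. Hence $q\le r^r$.

Next let $P$ be a polynomial in $z_1,\ldots,z_r$. Its average over all orderings of the roots is a symmetric polynomial in the roots of $Q_w$. It is therefore a polynomial in the coefficients of $Q_w$, and so a polynomial $P_0(w)$. Thus
$$\int wP\,d\nu=\int_\T wP_0(w)\,dm(w)=0.$$
This shows that $1\in\cD$, so $q\ge1$.

Finally, \eqref{eq:Product} and \eqref{eq:Telescope} with $\eta_i=z_i$ give $q=\sum_i\dim\cD_i$. Permuting the coordinates preserves $\nu$ and $\cH$, so the summands are equal.
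\end{proof}

Lemma~\ref{lem:Wold} now applies with $\zeta=w$ and with $\zeta=z_i$. We denote the resulting isometries by
$$V:L^2(\T)\otimes\cD\to L^2(\nu)\qquad\text{and}\qquad V_i:L^2(\T)\otimes\cD_i\to L^2(\nu).$$

\subsection{Proof of Theorem~\ref{thm:Block}}
Put $\cG=\cH\ominus v(w)\cH$. By Lemma~\ref{lem:Wold}, $\cG=V(\cK_v\otimes\cD)$. Since $V$ is an isometry and $\varphi(w)V(F\otimes h)=V(\varphi F\otimes h)$, the map $V$ identifies $A_v(\varphi)\otimes I_\cD$ with the compression to $\cG$ of multiplication by $\varphi(w)$.

By \eqref{eq:Norm}, $v(w)=\gamma\,u(z_1)\cdots u(z_r)$ almost everywhere on $\cX$. Applying \eqref{eq:Telescope} with $\eta_i=u(z_i)$, and then Lemma~\ref{lem:Wold}, we obtain
\begin{equation}
\label{eq:Blocks}
\cG=\bigoplus_{i=1}^r\cG_i,\qquad\text{where}\quad\cG_i=u(z_1)\cdots u(z_{i-1})\,V_i(\cK_u\otimes\cD_i).
\end{equation}
Choose an orthonormal basis of each $\cD_i$. By Lemma~\ref{lem:Dim} these bases contain $q$ vectors in total. Each basis vector $h\in\cD_i$ gives an isometry
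$$\iota_{i,h}:\cK_u\to\cG_i,\qquad\iota_{i,h}F=u(z_1)\cdots u(z_{i-1})\,F(z_i)\,h,$$
and by \eqref{eq:Blocks} the space $\cG$ is the orthogonal sum of their ranges. These $q$ isometries, followed by $V^{-1}$, define a unitary map $U$ from $\cK_u\otimes\C^q$ onto $\cK_v\otimes\cD\cong\cK_v\otimes\C^q$.

It remains to compute the diagonal blocks. The factors $u(z_j)$ are unimodular and $w=\theta(z_i)$. Hence, for $F,F'\in\cK_u$,
$$\bigl\langle\varphi(w)\,\iota_{i,h}F,\ \iota_{i,h}F'\bigr\rangle=\bigl\langle V_i\bigl((\varphi\circ\theta)F\otimes h\bigr),\ V_i(F'\otimes h)\bigr\rangle=\bigl\langle A_u(\varphi\circ\theta)F,\ F'\bigr\rangle.$$
This proves Theorem~\ref{thm:Block}.

\subsection{Comparing eigenvalue sums}
To analyze equality we will use the first piece of \eqref{eq:Blocks}, written in the variable $w$:
$$\cN=V^{-1}\cG_1\subset\cK_v\otimes\cD,\qquad\text{where}\quad\cG_1=\cH\ominus u(z_1)\cH.$$

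\begin{lemma}
\label{lem:Compare}
In the setting of Theorem~\ref{thm:Block}, let $A=A_v(\varphi)$ and $A'=A_u(\varphi\circ\theta)$. Suppose that both are Hermitian matrices of size greater than $K$, or that both are positive compact operators of infinite rank. Then
$$\Lambda_K(A')\le\Lambda_K(A).$$
Suppose in addition that equality holds and that the eigenvalues of $A$ are distinct. Let $\Pi$ be the projection onto the first $K$ eigenvectors of $A$. Then $(\Pi\otimes I)\cN$ is a non-zero subspace of $\cN$.
\end{lemma}

\begin{proof}
Let $\mathcal E\subset\cK_u$ be spanned by the first $K$ eigenvectors of $A'$. Put $\cM_i=\bigoplus_h\iota_{i,h}\mathcal E\subset\cG_i$ and $\cM=\bigoplus_i\cM_i$. Then $\dim\cM=qK$, and the compression of $A\otimes I$ to $V^{-1}\cM$ has trace $q\Lambda_K(A')$. By \eqref{eq:KyFan},
$$q\Lambda_K(A')\le\Lambda_{qK}(A\otimes I)=q\Lambda_K(A).$$
Under the additional hypotheses the maximizer in \eqref{eq:KyFan} is unique, so $\Pi\otimes I$ is the projection onto $V^{-1}\cM$. The projection onto $\cM$ maps $\cG_1$ onto $\cM_1$, which is non-zero by Lemma~\ref{lem:Dim}.
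\end{proof}

\begin{lemma}
\label{lem:N}
The closed subspace $\cN$ has the following properties.
\begin{itemize}
\item[(a)] It is invariant under $A_v(\overline\psi)\otimes I$ for every inner function $\psi$.
\item[(b)] If $0\ne h\in\cD_1$ and $F\in\cK_v$, then $F\otimes h\in\cN$ if and only if $F\circ\theta\in\cK_u$.
\item[(c)] If $0\ne h\in\cD$ and $F\otimes h\in\cN$, then $R\cdot(F\circ\theta)\in\cK_u$ for some non-zero rational function $R$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $y\in\cG_1$ and $y'\in\cG\ominus\cG_1$. Then $y'\in u(z_1)\cH$. Since $\psi(w)\cH\subset\cH$, we also have $\psi(w)y'\in u(z_1)\cH$. Hence $\langle\overline{\psi(w)}y,y'\rangle=\langle y,\psi(w)y'\rangle=0$, so the projection of $\overline{\psi(w)}y$ onto $\cG$ lies in $\cG_1$.

(b) We have $V(F\otimes h)=V_1((F\circ\theta)\otimes h)$ and $\cG_1=V_1(\cK_u\otimes\cD_1)$, and $V_1$ is injective.

(c) By Lemma~\ref{lem:Wold}, $\cD=\cH\ominus\theta(z_1)\cH=V_1(\cK_\theta\otimes\cD_1)$. So $h=\sum_jR_j(z_1)h_j$, where $(h_j)$ is an orthonormal basis of $\cD_1$ and the rational functions $R_j\in\cK_\theta$ are not all zero. Then
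$$V(F\otimes h)=V_1\Bigl(\sum_j\bigl(R_j\cdot(F\circ\theta)\bigr)\otimes h_j\Bigr).$$
If this lies in $\cG_1$, then every $R_j\cdot(F\circ\theta)$ lies in $\cK_u$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Subord}}
\label{sec:ProofSubord}
By Carath\'eodory's theorem \cite[Chapter I, Section 2]{Garnett}, any analytic function on $\D$ bounded by $1$ agrees at $0$, to any prescribed finite order, with a finite Blaschke product. Applying this to $\vartheta(z)/z$, we find a finite Blaschke product $\theta$ with $\theta(0)=0$ and the same first $N$ Taylor coefficients as $\vartheta$. Let $g_N$ be the Taylor polynomial of $g$ of degree $N-1$. Then
\begin{equation}
\label{eq:Truncate}
\mL_N(g)=\mT_N(g_N)\qquad\text{and}\qquad\mL_N(g\circ\vartheta)=\mT_N(g_N\circ\theta).
\end{equation}
By \eqref{eq:Product}, condition \eqref{eq:Norm} holds for $u=v=z^N$. Lemma~\ref{lem:Compare} with $\varphi=\Re g_N$ gives the inequalities for the eigenvalue sums. Both traces equal $N\Re g(0)$, so the first assertion follows.

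For the second, write $\|\cdot\|_{(K)}$ for the sum of the $K$ largest singular values. Deleting the off-diagonal blocks of a matrix does not increase a unitarily invariant norm, because the result is an average of unitary conjugates of the matrix. So Theorem~\ref{thm:Block} with $\varphi=g_N$ gives
$$q\,\|\mL_N(g\circ\vartheta)\|_{(K)}=\|\mL_N(g\circ\vartheta)\otimes I_q\|_{(qK)}\le\|\mL_N(g)\otimes I_q\|_{(qK)}=q\,\|\mL_N(g)\|_{(K)}.$$
By Fan's dominance theorem \cite[Chapter IV]{Bhatia}, an inequality that holds for all the norms $\|\cdot\|_{(K)}$ holds for every unitarily invariant norm.

\section{Proof of DPSS Eigenvalue Sum Bounds (Theorem~\ref{thm:DPSS})}
\label{sec:DPSS}

\subsection{The inequality}
Define
$$G(z)=\int_\T\frac{\zeta+z}{\zeta-z}\,\varphi(\zeta)\,dm(\zeta).$$
Expanding in powers of $z$ shows that $\Re\mL_N(G)=\mT_N(\varphi)$. The real part of $G$ is the Poisson integral of $\varphi$. Hence $G$ maps $\D$ into the strip $\{0<\Re\zeta<1\}$, and $G(0)=2W$.

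Let $g$ be the same integral for the arc $\{|f|\le W\}$, so that $\Re\mL_N(g)=\mB$. With $\alpha=2\pi W\in(0,\pi)$,
$$g(z)=2W+\frac2\pi\sum_{n=1}^\infty\frac{\sin n\alpha}{n}z^n,\qquad\text{and so}\qquad e^{\pi\ii g(z)}=\frac{e^{\ii\alpha}-z}{1-e^{\ii\alpha}z}.$$
This M\"obius transformation maps $\D$ onto $\C_+$. Therefore $g$ is a conformal map of $\D$ onto the strip, and $g(0)=2W$. The function $\vartheta=g^{-1}\circ G$ maps $\D$ into itself and fixes $0$. Since $G=g\circ\vartheta$, the inequality follows from Theorem~\ref{thm:Subord}.

\subsection{The case of equality}
Rotating $\varphi$ conjugates $\mT_N(\varphi)$ by a diagonal unitary matrix, so every arc gives equality.

Conversely, suppose that equality holds for some $K$ with $1\le K\le N-1$. Let $\theta$ be the Blaschke product in \eqref{eq:Truncate}, and suppose that its degree $r$ is at least $2$. Let $\Pi$ be the projection onto the span of $\vs_0,\ldots,\vs_{K-1}$. By Lemma~\ref{lem:Compare} and Lemma~\ref{lem:N}(b), the space
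$$\{F\in\cP_N:\ F\circ\theta\in\cP_N\}$$
is invariant under $\Pi$. If $\theta$ has a pole in $\C$, this space is $\cP_1$. Otherwise $\theta(z)=\kappa z^r$, and the space is $\cP_{\lceil N/r\rceil}$. In both cases it is $\cP_n$ for some $n$ with $1\le n\le N-1$.

Since $\Pi$ is self-adjoint, it commutes with the projection $P$ onto $\cP_n$. It also commutes with the tridiagonal matrix $\mJ$ of Section~\ref{sec:PrelimDPSS}. So it commutes with
$$P\mJ(I-P)=\tfrac12n(N-n)\,\ve_{n-1}\ve_n^*,$$
where $\ve_0,\ldots,\ve_{N-1}$ is the standard basis. This means that $(\Pi\ve_{n-1})\ve_n^*=\ve_{n-1}(\Pi\ve_n)^*$. Hence $\ve_{n-1}$ and $\ve_n$ are both in the range of $\Pi$ or both in its kernel. They are then both orthogonal to $\vs_{N-1}$ or both orthogonal to $\vs_0$. But an eigenvector of $\mJ$ satisfies a three-term recurrence with non-zero outer coefficients, so it cannot have two consecutive zero entries. This is a contradiction.

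Thus $r=1$. Since $N\ge2$, we get $|\vartheta'(0)|=|\theta'(0)|=1$, and $\vartheta$ is a rotation by Schwarz's lemma. Taking boundary values of $\Re G=\Re g\circ\vartheta$ shows that $\varphi$ is the indicator of an arc.

\section{Proof of PSWF Eigenvalue Sum Bounds (Theorem~\ref{thm:PSWF})}
\label{sec:PSWF}
We apply Theorem~\ref{thm:Block} directly, since a limiting argument from the discrete case would lose the description of equality. The operator $\cA(\varphi)$ changes only by a unitary equivalence when $\varphi$ is translated, so every interval gives equality.

\subsection{Reduction to finitely many intervals}
This step is the usual level set argument (compare \cite{NRT}). Let $y_0,\ldots,y_{K-1}$ be the first $K$ orthonormal eigenfunctions of $\cA(\varphi)$, and put $\rho=\sum_{k<K}|y_k|^2$. The function $\rho$ is real-analytic on $\R$, is not identically zero, and tends to $0$ at infinity. Its zeros are isolated, and it takes each positive value only finitely often. So the measure of $\{\rho>t\}$ depends continuously on $t>0$ and takes every positive value. Choose $t$ so that $E=\{\rho>t\}$ has measure $T$. Then $E$ is a finite union of bounded intervals, and
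$$\int(1_E-\varphi)\rho=\int(1_E-\varphi)(\rho-t)\ge0,$$
with equality only if $\varphi=1_E$ almost everywhere. By \eqref{eq:KyFan},
$$\Lambda_K(\cA(\varphi))=\int\varphi\rho\le\int_E\rho\le\Lambda_K(\cA(1_E)).$$
It therefore suffices to prove the theorem for $\varphi=1_E$, where
$$E=\bigcup_{j=1}^r(a_j,b_j),\qquad a_1<b_1<a_2<\cdots<a_r<b_r,\qquad\sum_{j=1}^r(b_j-a_j)=T.$$

\subsection{The inequality}
We use a classical measure-preserving change of variables, of the kind that goes back to Boole \cite{Boole} (see also \cite{SteinWeiss}). Let $p_a(x)=\prod_j(x-a_j)$ and $p_b(x)=\prod_j(x-b_j)$, and define
$$\sigma=\frac{p_b}{p_a},\qquad\beta=\frac T2\cdot\frac{1+\sigma}{1-\sigma}=\frac{(p_a+p_b)/2}{(p_a-p_b)/T}.$$
For $x\in\C_+$ we have $\sigma(x)=\exp\int_E\frac{dt}{t-x}$, and the imaginary part of the integral lies in $(0,\pi)$. So $\sigma$ maps $\C_+$ into itself, and the same is then true of $\beta$. On the real line, $\sigma$ is negative exactly on $E$. Hence
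\begin{equation}
\label{eq:Preimage}
E=\beta^{-1}\bigl((-\tfrac T2,\tfrac T2)\bigr).
\end{equation}
In the last expression for $\beta$, the numerator and denominator are coprime real monic polynomials of degrees $r$ and $r-1$. The equation $\beta(x)=y$ is therefore a monic equation of degree $r$, and the coefficient of $x^{r-1}$ gives
\begin{equation}
\label{eq:RootSum}
\sum_{x:\ \beta(x)=y}x=y+\frac12\sum_{j=1}^r(a_j+b_j).
\end{equation}

With the notation of Section~\ref{sec:Model}, put
$$\tau=\beta(\ii),\qquad\theta=C_\tau\circ\beta\circ C_\ii^{-1},\qquad u=u_\ii,\qquad v=u_\tau,\qquad\chi=1_{(-T/2,T/2)}\circ C_\tau^{-1}.$$
Then $\theta$ is a rational inner function of degree $r$ with $\theta(0)=0$. Multiplying \eqref{eq:RootSum} by $2\ii\Omega$ and exponentiating gives \eqref{eq:Norm}. By \eqref{eq:Preimage}, $\chi\circ\theta=1_E\circ C_\ii^{-1}$. So \eqref{eq:Transfer} shows that $A_v(\chi)$ has the eigenvalues $\tl_k(c)$ and that $A_u(\chi\circ\theta)$ has the eigenvalues $\tl_k(1_E)$. The inequality now follows from Lemma~\ref{lem:Compare}.

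\subsection{The case of equality}
Suppose that equality holds for some $K\ge1$. We will show that $\cN$ contains a non-zero element of the form $F\otimes h$, and then that this forces $r=1$.

Identify $\cK_v$ with $L^2(0,2\Omega)$ by means of $U_\tau$ followed by the unitary Fourier transform. Then $A_v(\chi)$ is the integral operator with kernel $\frac{\sin[T(s-s')/2]}{\pi(s-s')}$. Its first $K$ orthonormal eigenfunctions $e_0,\ldots,e_{K-1}$ therefore extend to entire functions. For $t\ge0$ and the inner function $\psi=\exp(\ii t\,C_\tau^{-1})$, the operator $A_v(\overline\psi)$ is the left shift
$$(S_tF)(s)=F(s+t),$$
where $F$ is set equal to $0$ beyond $2\Omega$. By Lemma~\ref{lem:Compare} and Lemma~\ref{lem:N}(a), the space $\cN$ is invariant under $\Pi\otimes I$ and under every $S_t\otimes I$.

Choose a non-zero $Y\in(\Pi\otimes I)\cN$. It is a combination of $e_0,\ldots,e_{K-1}$ with coefficients in $\cD$, so it is an entire $\cD$-valued function. Hence there are integers $j,l\ge0$, a non-zero vector $h\in\cD$, and scalars $\alpha_k$ that are not all zero, such that as $s\to0$,
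$$Y(2\Omega-s)=s^jh+O(s^{j+1})\qquad\text{and}\qquad e_k(s)=\alpha_ks^l+O(s^{l+1}).$$
Put $F=\sum_{k<K}\overline{\alpha_k}\,e_k\ne0$. For small $\epsilon>0$, the space $\cN$ contains
\begin{align*}
(\Pi S_{2\Omega-\epsilon}\otimes I)Y&=\sum_{k=0}^{K-1}e_k\otimes\int_0^\epsilon\overline{e_k(s)}\,Y\bigl(2\Omega-(\epsilon-s)\bigr)\,ds\\
&=\frac{j!\,l!}{(j+l+1)!}\,\epsilon^{j+l+1}\,F\otimes h+O(\epsilon^{j+l+2}).
\end{align*}
Dividing by $\epsilon^{j+l+1}$ and letting $\epsilon\to0$ gives $F\otimes h\in\cN$.

Now regard $F$ again as an element of $\cK_v$. By Lemma~\ref{lem:N}(c), $R\cdot(F\circ\theta)\in\cK_u$ for a non-zero rational function $R$. Let $F_1=U_\tau F$. This is a non-zero element of $e^{\ii\Omega x}PW_\Omega$, so it is entire and is not a polynomial. From the definitions of $U_\ii$, $U_\tau$, and $\theta$,
$$U_\ii\bigl(R\cdot(F\circ\theta)\bigr)=R_1\cdot(F_1\circ\beta)\quad\text{almost everywhere on }\R,$$
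where $R_1$ is a non-zero rational function. The left side belongs to $e^{\ii\Omega x}PW_\Omega$ and so is entire. By analytic continuation, $F_1\circ\beta$ is meromorphic on all of $\C$.

If $r\ge2$, then $\beta$ has a pole in $\C$. Since $F_1$ has an essential singularity at infinity, $F_1\circ\beta$ has an essential singularity at that pole. This is a contradiction. Hence $r=1$ and $E$ is an interval.

\section{Numerical Example}
\label{sec:Example}
We illustrate Theorem~\ref{thm:DPSS} with a family whose eigenvalues have a closed form. Let $N=4$ and $W=\frac14$, and for $0\le a\le1$ let
$$E_a=\{f:\ \cos4\pi f+2a\cos2\pi f+a^2>0\}.$$
Up to a finite set, this is the preimage of the arc $|f|<\frac14$ under $\theta(z)=z(z+a)/(1+az)$, so it has measure $\frac12$. It is a single arc for $a=1$ and a union of two arcs for $a<1$. Here $g(z)=\frac12+\frac2\pi\arctan z$, and expanding $g\circ\theta$ shows that the first column of $\mT_4(1_{E_a})$ is
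$$\Bigl(\frac12,\ \frac a\pi,\ \frac{1-a^2}\pi,\ \frac{2a^3-3a}{3\pi}\Bigr).$$
Separating symmetric and antisymmetric vectors gives the four eigenvalues
$$\frac12+\frac1\pi\left(\frac{\delta a^3}{3}\pm\sqrt{\Bigl(a-\frac{a^3}3\Bigr)^2+\bigl(1+\delta a-a^2\bigr)^2}\,\right),\qquad\delta\in\{1,-1\}.$$
Their values and partial sums, rounded to three decimals, are as follows.
\begin{center}
\begin{tabular}{c|cccc|ccc}
$a$&$\lambda_0$&$\lambda_1$&$\lambda_2$&$\lambda_3$&$\Lambda_1$&$\Lambda_2$&$\Lambda_3$\\\hline
$1$ (DPSS)&0.989&0.776&0.224&0.011&0.989&1.765&1.989\\
$3/4$&0.970&0.673&0.237&0.120&0.970&1.643&1.880\\
$1/2$&0.937&0.653&0.321&0.089&0.937&1.590&1.911\\
$0$&0.818&0.818&0.182&0.182&0.818&1.637&1.818
\end{tabular}
\end{center}
Every partial sum is largest for the single arc. The eigenvalue $\lambda_1$ is larger for $a=0$ than for $a=1$, so Theorem~\ref{thm:DPSS} cannot be strengthened to a comparison of individual eigenvalues. The sums $\Lambda_2$ and $\Lambda_3$ are also not monotone in $a$, so merging the two arcs along this path does not improve the concentration at every step.

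\begin{thebibliography}{99}
\bibitem{SlepianPollak} D. Slepian and H. O. Pollak. Prolate spheroidal wave functions, Fourier analysis and uncertainty I. \emph{Bell System Tech. J.}, 40:43--63, 1961.

\bibitem{Slepian78} D. Slepian. Prolate spheroidal wave functions, Fourier analysis, and uncertainty V: The discrete case. \emph{Bell System Tech. J.}, 57:1371--1430, 1978.

\bibitem{Thomson} D. J. Thomson. Spectrum estimation and harmonic analysis. \emph{Proc. IEEE}, 70:1055--1096, 1982.

\bibitem{DavenportWakin} M. A. Davenport and M. B. Wakin. Compressive sensing of analog signals using discrete prolate spheroidal sequences. \emph{Appl. Comput. Harmon. Anal.}, 33:438--472, 2012.

\bibitem{KRD} S. Karnik, J. Romberg, and M. A. Davenport. Improved bounds for the eigenvalues of prolate spheroidal wave functions and discrete prolate spheroidal sequences. \emph{Appl. Comput. Harmon. Anal.}, 55:97--128, 2021.

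\bibitem{DS89} D. L. Donoho and P. B. Stark. Uncertainty principles and signal recovery. \emph{SIAM J. Appl. Math.}, 49:906--931, 1989.

\bibitem{AS} L. D. Abreu and M. Speckbacher. Optimal concentration in the Paley-Wiener space. arXiv:2607.19192, 2026.

\bibitem{Fan} K. Fan. On a theorem of Weyl concerning eigenvalues of linear transformations I. \emph{Proc. Nat. Acad. Sci. USA}, 35:652--655, 1949.

\bibitem{Sarason} D. Sarason. Algebraic properties of truncated Toeplitz operators. \emph{Oper. Matrices}, 1:491--526, 2007.

\bibitem{LandauWidom} H. J. Landau and H. Widom. Eigenvalue distribution of time and frequency limiting. \emph{J. Math. Anal. Appl.}, 77:469--481, 1980.

\bibitem{Kulikov} A. Kulikov. Sharp estimates for eigenvalues of localization operators before the plunge region. arXiv:2603.07407, 2026.

\bibitem{KulikovLarsen} A. Kulikov and M. Dam Larsen. Sharp estimates for eigenvalues of localization operators with applications to area laws. arXiv:2603.23832, 2026.

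\bibitem{GHM} L. Gomez, H. Huber, and A. Mayeli. Displacement structure and eigenvalue bounds for multiband prolate matrices. arXiv:2610.32082, 2026.

\bibitem{DS93} D. L. Donoho and P. B. Stark. A note on rearrangements, spectral concentration, and the zero-order prolate spheroidal wavefunction. \emph{IEEE Trans. Inform. Theory}, 39:257--260, 1993.

\bibitem{Zelent} D. Zelent. Stability of concentration in the Paley-Wiener space. arXiv:2610.01299, 2026.

\bibitem{NicolaTilli} F. Nicola and P. Tilli. The Faber--Krahn inequality for the short-time Fourier transform. \emph{Invent. Math.}, 230:1--30, 2022.

\bibitem{NRT} F. Nicola, F. Riccardi, and P. Tilli. On the existence of extremizers for the sum of eigenvalues of Toeplitz operators. arXiv:2607.20965, 2026.

\bibitem{ZhuWakin} Z. Zhu and M. B. Wakin. Approximating sampled sinusoids and multiband signals using multiband modulated DPSS dictionaries. \emph{J. Fourier Anal. Appl.}, 23:1263--1310, 2017.

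\bibitem{GioevKlich} D. Gioev and I. Klich. Entanglement entropy of fermions in any dimension and the Widom conjecture. \emph{Phys. Rev. Lett.}, 96:100503, 2006.

\bibitem{Littlewood} J. E. Littlewood. On inequalities in the theory of functions. \emph{Proc. London Math. Soc. (2)}, 23:481--519, 1925.

\bibitem{Rogosinski} W. Rogosinski. On the coefficients of subordinate functions. \emph{Proc. London Math. Soc. (2)}, 48:48--82, 1943.

\bibitem{HH} U. Haagerup and P. de la Harpe. The numerical radius of a nilpotent operator on a Hilbert space. \emph{Proc. Amer. Math. Soc.}, 115:371--379, 1992.

\bibitem{BCL} C. A. Berger, L. A. Coburn, and A. Lebow. Representation and index theory for $C^*$-algebras generated by commuting isometries. \emph{J. Funct. Anal.}, 27:51--99, 1978.

\bibitem{Garnett} J. B. Garnett. \emph{Bounded Analytic Functions}. Academic Press, 1981.

\bibitem{Bhatia} R. Bhatia. \emph{Matrix Analysis}. Springer, 1997.

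\bibitem{Boole} G. Boole. On the comparison of transcendents, with certain applications to the theory of definite integrals. \emph{Philos. Trans. Roy. Soc. London}, 147:745--803, 1857.

\bibitem{SteinWeiss} E. M. Stein and G. Weiss. An extension of a theorem of Marcinkiewicz and some of its applications. \emph{J. Math. Mech.}, 8:263--284, 1959.

\bibitem{HKPV} J. B. Hough, M. Krishnapur, Y. Peres, and B. Vir\'ag. Determinantal processes and independence. \emph{Probab. Surv.}, 3:206--229, 2006.

\bibitem{KarlinNovikoff} S. Karlin and A. Novikoff. Generalized convex inequalities. \emph{Pacific J. Math.}, 13:1251--1279, 1963.
\end{thebibliography}

\appendix

\section{The Wold decomposition}
\label{sec:Wold}
The material in both appendices is standard. We include the arguments in the exact form that we use.

\begin{proof}[Proof of Lemma~\ref{lem:Wold}]
Let $h,h'\in\cD$. For $n\ge1$ we have $\zeta^nh,\zeta^nh'\in\zeta\cH$, and so $\int\zeta^nh\overline{h'}\,d\nu=0$ for every integer $n\ne0$. Comparing Fourier coefficients shows that the image of the measure $h\overline{h'}\,d\nu$ under $\zeta$ is $\langle h,h'\rangle\,dm$. Hence
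$$\langle F(\zeta)h,F'(\zeta)h'\rangle=\langle F,F'\rangle\langle h,h'\rangle\quad\text{for all}\quad F,F'\in L^2(\T),$$
and $V$ is an isometry.

Multiplication by $\zeta$ is an isometry of $\cH$, and its Wold decomposition is
$$\cH=\Bigl(\bigoplus_{n\ge0}\zeta^n\cD\Bigr)\oplus\cH_\infty=V(H^2\otimes\cD)\oplus\cH_\infty,\qquad\text{where}\quad\cH_\infty=\bigcap_{n\ge0}\zeta^n\cH.$$
Since $\zeta\cH_\infty=\cH_\infty$, the space $\cH_\infty$ is invariant under multiplication by trigonometric polynomials in $\zeta$. The Fej\'er means of any $\psi\in L^\infty(\T)$ converge to $\psi$ boundedly almost everywhere, and the distribution of $\zeta$ is absolutely continuous. By dominated convergence, $\cH_\infty$ is invariant under multiplication by $\psi(\zeta)$. Taking $\psi=u$ and $\psi=\overline u$ gives $u(\zeta)\cH_\infty=\cH_\infty$. Therefore
$$u(\zeta)\cH=V(uH^2\otimes\cD)\oplus\cH_\infty,$$
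which proves both remaining assertions.
\end{proof}

\section{Consequences of majorization}

\begin{proof}[Proof of Corollary~\ref{cor:Traces}]
For a decreasing summable sequence $(p_k)$ in $[0,1]$ and $t>0$,
$$\sum_k\min\{p_k,t\}=\sum_kp_k-\max_{K\ge0}\Bigl(\sum_{k<K}p_k-Kt\Bigr).$$
So Theorems~\ref{thm:DPSS} and \ref{thm:PSWF}, together with the equality of the traces, prove the claim for $\Phi(\lambda)=\min\{\lambda,t\}$. A concave piecewise linear function vanishing at $0$ is a linear function plus a non-negative combination of such functions, so the claim holds for it as well. A general $\Phi$ is the increasing limit of its piecewise linear interpolants on the dyadic grids. These are all at least $\Phi(1)\lambda$, so monotone convergence applies.

It remains to check \eqref{eq:LogBound} for an interval. Rescale so that $\Omega=\pi$, which gives $2\pi T=4c$. Then
$$\sum_k\tl_k(c)\bigl(1-\tl_k(c)\bigr)=\int_\R\frac{\sin^2\pi x}{\pi^2x^2}\min\{|x|,T\}\,dx\ge\frac1{\pi^2}\int_0^{4c}\frac{1-\cos y}{y}\,dy.$$
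The last integral equals $\log(4c)+\gamma_0-\operatorname{Ci}(4c)$, where $\gamma_0>0.57$ is Euler's constant and $\operatorname{Ci}$ is the cosine integral. The maximum of $\operatorname{Ci}$ on $(0,\infty)$ is $\operatorname{Ci}(\pi/2)<0.48$, and \eqref{eq:LogBound} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Counts}]
The claim is trivial if $E$ is a null set, if $m(E)=1$, or if $N=1$, so we exclude these cases. Both point processes are determinantal, and their kernels are those of the projections onto $\cP_N$ and $PW_\pi$. By \cite{HKPV}, $X(E)$ is distributed as a sum of independent Bernoulli variables whose means $p_k$ are the eigenvalues of $\mT_N(1_E)$ or $\cA(1_E)$. Let $p_k^*$ be the corresponding means for $I$. By Theorems~\ref{thm:DPSS} and \ref{thm:PSWF}, $p^*$ majorizes $p$.

For finite sequences the conclusion is a classical inequality \cite{KarlinNovikoff}, with the following short proof. As a function of two of the means, the expectation of $\Psi$ has the form $c_0+c_1(p_i+p_j)+c_2p_ip_j$. Here $c_2$ is an expected second difference of $\Psi$, so $c_2\ge0$. Moving $p_i$ and $p_j$ closer together with their sum fixed therefore does not decrease the expectation. Finitely many such moves lead from $p^*$ to $p$ \cite[Chapter II]{Bhatia}.

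For infinite sequences, keep the first $n$ terms of $p$. Cut off $p^*$ where its running sum reaches $\sum_{k<n}p_k$, reducing the last retained term if necessary and padding with zeros to length $n$. The truncated $p^*$ majorizes the truncated $p$, and both increase termwise to the original sequences as $n\to\infty$. Monotone convergence gives the claim for $\Psi(x)=\max\{x-j,0\}$ with $j\ge1$. On the non-negative integers, every convex function is an affine function plus a series in these functions with non-negative coefficients. Since $X(E)$ and $X(I)$ have the same mean, the general case follows.
\end{proof}

\end{document}
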